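\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\def\cM{\mathcal{M}}
\def\cG{\mathcal{G}}
\def\cB{\mathcal{B}}
\def\cA{\mathcal{A}}
\def\cI{\mathcal{I}}
\def\cO{\mathcal{O}}
\def\eps{\varepsilon}
\def\Sing{\mathrm{Sing}}
\def\osc{\mathrm{osc}}
\def\tQ{\widetilde{Q}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Ergodicity and polynomial decay of correlations for all nonpositively curved surfaces of higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the geodesic flow of an arbitrary closed surface of nonpositive curvature and genus at least two. We prove that the geodesics along which the curvature vanishes form a set of zero Liouville measure. By Pesin's theorem the flow is therefore ergodic and Bernoulli, which settles the two-dimensional case of the ergodicity problem for rank one manifolds. For smooth metrics we also prove that correlations of H\"older observables decay polynomially, with an exponent that does not depend on the surface. Nothing is assumed about the zero set of the curvature or about its order of vanishing. The proofs combine a velocity averaging inequality, a distortion bound based on the Remez inequality, and a quantitative Hopf argument.
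\end{abstract}

\centerline{AMS classification numbers: 37D25, 37D40, 37A25}

\tableofcontents

\section{Introduction and the main results}

\subsection{Motivation and relevant works}

Let $\Phi^t$ be a flow that preserves a probability measure $\mu$ on a space $\cM$. The correlations of two observables $f$ and $g$ are
\[
C_t(f,g)=\int_{\cM}(f\circ\Phi^t)\,g\,d\mu-\int_{\cM} f\,d\mu\int_{\cM} g\,d\mu .
\]
In a nonuniformly hyperbolic system an orbit may go for a long time with almost no expansion, and such episodes slow down the decay of $C_t$. The standard way to measure their effect is to induce on a set where the hyperbolicity is uniform. The tail of the return time then bounds the correlations from above \cite{Y99,CZ} and from below \cite{Sa,Go}. Vaienti and Zhang \cite{VZ} asked which features of a nonuniformly hyperbolic system are responsible for slow decay. For a class of two-dimensional maps that includes semidispersing billiards, they expressed the answer through this tail. Further sharp results for maps and flows were obtained in \cite{BMT,BBM}.

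In such theorems, mixing and the tail estimate are hypotheses. They are verified one example at a time, from an explicit description of the orbits on which hyperbolicity fails. One would like to know whether the geometry alone can force them, when no such description is available.

The classical test case is the geodesic flow on a closed surface of nonpositive curvature, which is the smooth counterpart of a semidispersing billiard. In negative curvature the flow is ergodic by Hopf \cite{Ho}, and it mixes exponentially by Dolgopyat \cite{Do}, following Chernov \cite{Ch}. In nonpositive curvature and genus at least two, Pesin \cite{Pe} proved in 1977 that the flow is ergodic and Bernoulli on the set of geodesics that meet negative curvature; see also \cite{BB,Bu}. Whether this set has full measure is a well-known problem; see \cite{BP,BM}. The answer is easily seen to be positive for analytic metrics. Wu \cite{Wu} and Wu, Liu and Wang \cite{WLW} obtained it when the region of negative curvature has finitely many components. As far as we know, the general case has remained open.

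Less is known about rates. Lima, Matheus and Melbourne \cite{LMM1} proved polynomial decay when the curvature vanishes only on one closed geodesic, near which the surface is a surface of revolution with a power-law profile. In \cite{LMM2} they treated a flat cylinder with necks of this kind, and found the rate $1/t$.

In this paper we prove ergodicity and polynomial decay with no assumption on the flat part of the surface. The argument has three ingredients.

The first is an inequality that bounds the gradient of the average of a function over all directions. The bound is the product of the norms of its derivatives along and across the geodesics. We deduce it from the identities of Guillemin and Kazhdan \cite{GK}, using the monotonicity that also underlies the Beurling transform of \cite{PSU}. It is a curved analogue of the velocity averaging lemmas of kinetic theory \cite{GLPS}. We apply it to a cutoff of the geodesics that are almost flat for a time $L$. The two derivatives have sizes $\cO(1/L)$ and $o(L)$, and this already gives ergodicity.

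The second is a distortion bound for short arcs of large circles. Comparisons of Riccati solutions on neighboring geodesics were developed by Gerber and Ni\c{t}ic\u{a} \cite{GN}, and by Gerber and Wilkinson \cite{GW} under finite-order conditions on the curvature. We replace such conditions by Taylor approximation and the Remez inequality.

The third is a quantitative form of the Hopf argument. As in Babillot's proof of mixing \cite{Ba}, we handle the flow direction with the cross-ratio, which is the Liouville measure of a rectangle of geodesics \cite{Ot}.

The exponent that we obtain is very small, and we do not determine the optimal one. We also leave open the ergodicity problem in dimension three and higher.

\subsection{Assumptions}

Let $Q$ be a Riemannian surface with Gaussian curvature $K$, and let $\pi\colon\cM\to Q$ be its unit tangent bundle. We write $\Phi^t$ for the geodesic flow, $\mu$ for the normalized Liouville measure, and $\gamma_v(t)=\pi\Phi^tv$.

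\medskip
\noindent(\textbf{H1}) \textbf{Geometry.} The surface $Q$ is closed, connected and oriented, of genus at least two. The metric is of class $C^4$, and $K\le0$.

\medskip
\noindent(\textbf{H2}) \textbf{Smoothness.} The metric is of class $C^\infty$.

\medskip
\noindent\textbf{Remark.} The genus is used only to ensure that $K<0$ somewhere. Nonorientable surfaces of negative Euler characteristic are covered by passing to the double cover. Assumption (\textbf{H2}) is needed only for the rates.

\medskip
The \emph{singular set} is
\[
\Sing=\{v\in\cM: K(\gamma_v(t))=0\ \text{for all } t\in\mathbb{R}\}.
\]
We use the following theorem of Pesin \cite{Pe} (see also \cite{BB,Bu,BP}): \emph{under} (\textbf{H1}), \emph{the restriction of the flow to $\cM\setminus\Sing$ is ergodic and Bernoulli with respect to $\mu$.} It is needed only for the last assertion of Theorem \ref{thm:erg}.

\subsection{Main results}

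\begin{theorem}\label{thm:erg}
Under {\rm(\textbf{H1})} we have $\mu(\Sing)=0$. Consequently the geodesic flow is ergodic and Bernoulli with respect to the Liouville measure.
\end{theorem}

The next result bounds the measure of the geodesics that are almost flat for a long time. It plays the role of the tail hypothesis in the inducing scheme.

\begin{theorem}\label{thm:tail}
Under {\rm(\textbf{H1})--(\textbf{H2})} there is $C>0$ such that for all $t\ge1$,
\[
\mu\Bigl\{v:\int_0^t|K(\gamma_v(\tau))|\,d\tau\le\frac1t\Bigr\}\le C\,t^{-1/18}.
\]
\end{theorem}

Our main quantitative result is the following. Here $\|\cdot\|_{C^\alpha}$ is the H\"older norm on $\cM$, which is the Lipschitz norm when $\alpha=1$.

\begin{theorem}\label{thm:mix}
There is an absolute constant $\beta\in(0,1)$ with the following property. For every surface satisfying {\rm(\textbf{H1})--(\textbf{H2})} and every $\alpha\in(0,1]$, there is $C>0$ such that
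\[
|C_t(f,g)|\le C\,\|f\|_{C^\alpha}\|g\|_{C^\alpha}\,t^{-\alpha\beta}
\]
for all $\alpha$-H\"older functions $f,g$ on $\cM$ and all $t\ge1$.
\end{theorem}

Theorems \ref{thm:erg} and \ref{thm:tail} are proved in Sections \ref{sec:avg} and \ref{sec:erg}. Theorem \ref{thm:mix} is proved in Sections \ref{sec:dist}--\ref{sec:mix}. Section \ref{sec:app} contains applications.

The letters $c$ and $C$ denote positive constants that may depend on the surface and may change from line to line. A constant is \emph{absolute} if it does not depend on the surface. We write $\mu(f)=\int f\,d\mu$. The norms $\|\cdot\|_p$ and the inner product $\langle\cdot,\cdot\rangle$ refer to $\mu$.

\section{Jacobi fields and circles}

Put $\kappa=-K\ge0$ and $\kappa_v(t)=\kappa(\gamma_v(t))$. Let $X$ be the generator of the flow, and let $V$ be the generator of the rotation of the fibers. Together with the horizontal field $H$ they satisfy
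\begin{equation}\label{frame}
[V,X]=H,\qquad [V,H]=-X,\qquad [X,H]=-\kappa V .
\end{equation}
All three fields preserve $\mu$, and we give $\cM$ the metric in which they are orthonormal. If $y''=\kappa_vy$, then
\begin{equation}\label{jacobi}
D\Phi^t\bigl(y(0)H+y'(0)V\bigr)=y(t)H+y'(t)V .
\end{equation}

Since $\kappa$ is nonnegative and $C^2$, Taylor's formula in the direction $-\nabla\kappa$ gives $0\le\kappa-t|\nabla\kappa|+Ct^2$ for all $t\ge0$. This yields Glaeser's inequality
\begin{equation}\label{glaeser}
|\nabla\kappa|\le C\sqrt\kappa .
\end{equation}

Let $\tQ$ be the universal cover. Functions and subsets of $\cM$ are lifted to its unit tangent bundle without change of notation. For $R>0$, let $z=z_v$ solve $z''=\kappa_vz$ with $z(0)=1$ and $z(R)=0$. This function is convex and decreasing on $[0,R]$. The number $h_R(v)=-z'(0)$ is the curvature at $\pi v$ of the circle in $\tQ$ centered at $\gamma_v(R)$. The index lemma states that
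\begin{equation}\label{index}
h_R(v)=\min\Bigl\{\int_0^R(y'^2+\kappa_vy^2)\,dt:\ y(0)=1,\ y(R)=0\Bigr\},
\end{equation}
and that the minimum is attained at $z$. Hence $1/R\le h_R\le C$ for $R\ge1$. As $R\to\infty$, $h_R$ decreases to a limit $h_\infty\ge0$, the curvature of the stable horocycle.

\begin{lemma}\label{lem:h}
{\rm(a)} If $0<b\le1$ and $\int_0^L\kappa_v\ge b/L$, then $h_\infty(v)\ge b/(4L)$.

\noindent{\rm(b)} For $R\ge1$ we have $|\nabla h_R|\le CR^2$ on $\cM$.
\end{lemma}

\begin{proof}
(a) Let $R>L$. If $z\ge1/2$ on $[0,L]$, then $\int\kappa_vz^2\ge b/(4L)$. Otherwise $\int z'^2\ge1/(4L)$ by the Cauchy--Schwarz inequality. Now use \eqref{index}.

(b) Integrating the derivative of the Wronskian gives
$h_R(v')-h_R(v)=\int_0^R(\kappa_{v'}-\kappa_v)z_vz_{v'}\,dt$. Therefore
\[
dh_R(\xi)=\int_0^R d\kappa\bigl(D(\pi\Phi^t)\xi\bigr)\,z(t)^2\,dt .
\]
For $\xi=X$ this is $\cO(R)$. For $\xi=H$ or $V$, the solution in \eqref{jacobi} is
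\[
y(t)=y(0)z(t)+\bigl(y'(0)+h_R(v)y(0)\bigr)z(t)\int_0^tz(\tau)^{-2}d\tau .
\]
Since $z$ decreases, $z(t)|y(t)|\le C(1+t)$, and the bound follows.
\end{proof}

In polar coordinates about $q\in\tQ$ the metric is $d\varrho^2+J(\varrho,\theta)^2d\theta^2$. The curvature of the circles about $q$ is $\partial_\varrho\log J$. We write $J(x,q)$ for the value of $J$ at the point $x$; it is symmetric in $x$ and $q$. Suppose that $x$ lies on the segment from $p$ to $q$, and let $h^-$ and $h^+$ be the curvatures at $x$ of the circles about $p$ and $q$. The constancy of the Wronskian gives
\begin{equation}\label{wronsk}
J(p,q)=J(x,p)\,J(x,q)\,(h^-+h^+).
\end{equation}

\section{Velocity averaging and almost flat geodesics}\label{sec:avg}

Fix a small disc $D_0\subset Q$ on whose closure $\kappa>0$, and put $\cM_0=\pi^{-1}D_0$.

\subsection{The averaging inequality}

For a function $u$ on $\cM$, let $\bar u\colon Q\to\mathbb{R}$ be its average over the fibers.

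\begin{proposition}\label{prop:avg}
Assume {\rm(\textbf{H1})}. Every Lipschitz function $u\colon\cM\to\mathbb{R}$ satisfies
\begin{equation}\label{avg1}
\|\nabla\bar u\|_2^2\le4\,\|Xu\|_2\,\|Hu\|_2
\end{equation}
and
\begin{equation}\label{avg2}
\mu(u)\le\sup_{\cM_0}u+C\bigl(\|Xu\|_2\,\|Hu\|_2\bigr)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Both sides of \eqref{avg1} are continuous on the Sobolev space $W^{1,2}(\cM)$, so we may assume $u\in C^2$. Expand $u=\sum_{k\in\mathbb{Z}}u_k$ with $Vu_k=iku_k$, so that $u_0=\bar u\circ\pi$. Following \cite{GK}, put $\eta_\pm=\frac12(X\mp iH)$. By \eqref{frame},
\[
[V,\eta_\pm]=\pm i\eta_\pm,\qquad \eta_+^*=-\eta_-,\qquad[\eta_+,\eta_-]=-\tfrac i2\kappa V .
\]
Thus $\eta_\pm$ maps the $k$-th mode to the $(k\pm1)$-st. Moreover, for $k\ge0$,
\begin{equation}\label{GK}
\|\eta_+u_k\|_2^2-\|\eta_-u_k\|_2^2=\langle[\eta_+,\eta_-]u_k,u_k\rangle=\frac k2\int\kappa|u_k|^2d\mu\ge0 .
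\end{equation}
The $k$-th modes of $Xu$ and $-iHu$ are $\eta_+u_{k-1}+\eta_-u_{k+1}$ and $\eta_+u_{k-1}-\eta_-u_{k+1}$. For $k\ge1$, \eqref{GK} therefore gives
\begin{align*}
\operatorname{Re}\langle(Xu)_k,(-iHu)_k\rangle
&=\|\eta_+u_{k-1}\|_2^2-\|\eta_-u_{k+1}\|_2^2\\
&\ge\|\eta_+u_{k-1}\|_2^2-\|\eta_+u_{k+1}\|_2^2 .
\end{align*}
Sum over $k=1,3,5,\dots$. Since $\eta_+u\in L^2$, the right side telescopes to $\|\eta_+u_0\|_2^2=\frac14\|\nabla\bar u\|_2^2$. The sum of the left sides is at most $\|Xu\|_2\|Hu\|_2$. This proves \eqref{avg1}.

The Poincar\'e inequality on $Q$ gives $\|\bar u-\mu(u)\|_2\le C\|\nabla\bar u\|_2$. Hence the mean of $\bar u$ over $D_0$ differs from $\mu(u)$ by at most $C\|\nabla\bar u\|_2$, which proves \eqref{avg2}.
\end{proof}

\subsection{A cutoff function}

Fix a smooth function $\chi\colon[0,\infty)\to[0,1]$ that equals $1$ on $[0,1/2]$ and vanishes on $[1,\infty)$. For $L\ge1$ define
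\begin{equation}\label{uL}
u_L(v)=\frac1L\int_0^L\chi\Bigl(L\int_{s-L}^s\kappa_v(t)\,dt\Bigr)ds .
\end{equation}
Then $u_L$ is $C^1$, and $0\le u_L\le1$. Every window $[s-L,s]$ lies in $[-L,L]$ and contains $[0,L/2]$ or $[-L/2,0]$. It follows that $u_L=0$ on $\cM_0$ for large $L$, and that
\begin{equation}\label{uL1}
u_L(v)=1\quad\text{whenever}\quad\int_{-L}^L\kappa_v\le\frac1{2L}.
\end{equation}

\begin{lemma}\label{lem:cut}
Assume {\rm(\textbf{H1})}.
\begin{itemize}
\item[(a)] $|Xu_L|\le1/L$.
\item[(b)] $\|Hu_L\|_2=o(L)$ as $L\to\infty$.
\item[(c)] Under {\rm(\textbf{H2})}, $\|Hu_L\|_2\le CL^{8/9}$.
\item[(d)] If $u_L(v_0)<1$, then for one choice of the sign we have $h_\infty(\pm v)\ge1/(32L)$ for all $v$ with $d(v,v_0)\le cL^{-2}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $u_L=\frac1L\int_0^Lw\circ\Phi^s\,ds$, where $w(v)=\chi(L\int_{-L}^0\kappa_v)$. Hence $Xu_L=(w\circ\Phi^L-w)/L$.

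(b) Let $I\ni0$ be an interval of length $L$, and put $k_I(v)=L\int_I\kappa_v$. Suppose that $k_I(v)\le1$. A solution of $y''=\kappa_vy$ satisfies
\[
y(t)=y(0)+ty'(0)+\int_0^t(t-\tau)\kappa_v(\tau)y(\tau)\,d\tau .
\]
By Gronwall's lemma, $|y|\le e\,(|y(0)|+L|y'(0)|)$ on $I$. By \eqref{glaeser} and the Cauchy--Schwarz inequality,
\[
\int_I|\nabla\kappa|(\gamma_v(t))\,dt\le C\Bigl(L\int_I\kappa_v\Bigr)^{1/2}\le C .
\]
Using \eqref{jacobi}, we conclude that on the set $\{k_I\le1\}$,
\begin{equation}\label{dk}
|Hk_I|\le eL\int_I|\nabla\kappa|(\gamma_v(t))\,dt\le CL,\qquad|\nabla k_I|\le CL^2 .
\end{equation}
Only windows with $1/2<k_I<1$ contribute to $Hu_L$, so $|Hu_L|\le CL$.

If $v\in\Sing$, no window contributes. If $\kappa_v$ is positive somewhere on each half-line, then no window contributes once $L$ is large. By Poincar\'e recurrence, almost every $v$ is of one of these two kinds. Dominated convergence gives (b).

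(c) For small $\delta>0$ put $g_\delta=|\nabla\kappa|\,\mathbf 1_{\{\kappa\le\delta\}}$. We first show that $\|g_\delta\|_1\le C\delta^{3/4}$. Cover $Q$ by finitely many coordinate squares, and cut each coordinate line into $\cO(\delta^{-1/4})$ intervals of length at most $\delta^{1/4}$. On such an interval there is a polynomial $P$ of degree at most three with $\kappa=P+\cO(\delta)$ and $\kappa'=P'+\cO(\delta^{3/4})$. Since $P$ has at most three intervals of monotonicity, the integral of $|P'|$ over $\{|P|\le C\delta\}$ is $\cO(\delta)$. So each interval contributes $\cO(\delta)$ to the integral of $|\kappa'|$ over $\{\kappa\le\delta\}$. Summing and using Fubini's theorem proves the claim.

By \eqref{glaeser} we have $g_\delta\le C\delta^{1/2}$, so $\|g_\delta\|_2\le C\delta^{5/8}$. By \eqref{glaeser} again, $|\nabla\kappa|\le C\delta^{-1/2}\kappa+g_\delta$. Inserting this in \eqref{dk} gives
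\[
|Hu_L(v)|\le C\delta^{-1/2}+CL\int_{-L}^Lg_\delta(\gamma_v(t))\,dt .
\]
As $\mu$ is invariant, $\|Hu_L\|_2\le C\delta^{-1/2}+CL^2\delta^{5/8}$. Take $\delta=L^{-16/9}$.

(d) By \eqref{uL1}, $k_{[0,L]}(\pm v_0)>1/4$ for one of the signs. By \eqref{dk}, the function $\min\{1,k_{[0,L]}\}$ is $CL^2$-Lipschitz. Hence $k_{[0,L]}(\pm v)\ge1/8$ when $d(v,v_0)\le cL^{-2}$. Apply Lemma \ref{lem:h}(a).
\end{proof}

\section{Proof of Theorem \ref{thm:erg} and Theorem \ref{thm:tail}}\label{sec:erg}

Apply \eqref{avg2} to $u_L$, which vanishes on $\cM_0$ for large $L$ and equals $1$ on $\Sing$. By Lemma \ref{lem:cut}(a) and (b),
\[
\mu(\Sing)\le\mu(u_L)\le C\big(\|Hu_L\|_2/L\big)^{1/2}\longrightarrow0 .
\]
Together with Pesin's theorem, this proves Theorem \ref{thm:erg}.

Under (\textbf{H2}), Lemma \ref{lem:cut}(c) gives instead
\begin{equation}\label{muL}
\mu(u_L)\le CL^{-1/18}.
\end{equation}
Theorem \ref{thm:tail} follows from \eqref{uL1} with $t=2L$ and the invariance of $\mu$. \qed

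\medskip
From now on we assume (\textbf{H1})--(\textbf{H2}). For $s\ge1$ define
\[
\cG_s=\Bigl\{v:\int_0^th_\infty(\Phi^\tau v)\,d\tau\ge\sqrt t\ \text{ for all }t\ge s\Bigr\}.
\]

\begin{lemma}\label{lem:good}
We have $\mu(\cM\setminus\cG_s)\le Cs^{-1/36}$.
\end{lemma}

\begin{proof}
Theorem \ref{thm:tail} and Lemma \ref{lem:h}(a) give $\mu(h_\infty<\eps)\le C\eps^{1/18}$. Let $t_j=4^js$ for $j\ge0$. By Markov's inequality, outside a set of measure $Ct_j^{-1/36}$ we have $h_\infty(\Phi^\tau v)\ge4/\sqrt{t_j}$ for at least half of the times $\tau\in[0,t_j]$. The integral over $[0,t_j]$ is then at least $2\sqrt{t_j}=\sqrt{t_{j+1}}$. This gives the required inequality for all $t\in[t_j,t_{j+1}]$. Now sum over $j$.
\end{proof}

\section{Distortion bounds}\label{sec:dist}

Membership in $\cG_s$ is an infinitesimal condition along a single geodesic. In this section we show that it controls a neighborhood of radius $s^{-1/N}$, for any fixed $N$. This radius can be made much larger than the measure of the complement of $\cG_s$, which is what the Hopf argument will need.

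Use polar coordinates about a point $q\in\tQ$, and put $h=\partial_\varrho\log J$. For a nondegenerate interval $I$ of angles, let $\ell(\varrho)=\int_IJ(\varrho,\theta)\,d\theta$ be the length of the corresponding arc of radius $\varrho$.

\begin{lemma}\label{lem:remez}
For each integer $r\ge2$ there are an absolute constant $A=A_r\ge2$ and constants $C,\eps_0>0$ with the following property. If $R\ge1$ and $\ell(R)\le\eps_0$, then for $0<\varrho\le R$ and $\theta,\theta'\in I$,
\begin{align}
|h(\varrho,\theta)-h(\varrho,\theta')|&\le C\ell(\varrho)^{1/2},\label{holder}\\
h(\varrho,\theta)&\le A\,\frac{\ell'(\varrho)}{\ell(\varrho)}+C\ell(\varrho)^{r/2}.\label{remez}
\end{align}
\end{lemma}

\begin{proof}
The difference $w=h(\cdot,\theta)-h(\cdot,\theta')$ tends to $0$ at the origin. We have $\partial_\varrho h+h^2=\kappa$ and $h\ge0$, and $\ell$ is increasing. Hence $|w|'\le C\ell(\varrho)-w^2$ almost everywhere on $(0,\varrho]$. This gives \eqref{holder}.

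For \eqref{remez}, let $\bar\kappa(\sigma)$ be the mean of $\kappa$ on the arc of radius $\sigma$, with respect to arc length. Then $\ell''=\bar\kappa\ell$ and $\ell(0)=0$, so
\begin{equation}\label{energy}
\int_0^\varrho(\ell'^2+\bar\kappa\ell^2)\,d\sigma=\ell(\varrho)\ell'(\varrho).
\end{equation}
By convexity, $0\le\ell'\le\ell'(R)\le C\ell(R)\le1/2$ on $[0,R]$. In particular $\ell(\sigma)\le\sigma/2$, and
\begin{equation}\label{slow}
\tfrac12\ell(\sigma)\le\ell(\tau)\le\ell(\sigma)\qquad\text{for }\sigma-\ell(\sigma)\le\tau\le\sigma .
\end{equation}
The region $Z=[\sigma-\ell(\sigma),\sigma]\times I$ therefore has area at least $\ell(\sigma)^2/2$. It lies in the ball of radius $2\ell(\sigma)$ about the point $(\sigma,\theta)$.

We use the following weak form of the Remez inequality. If $P$ is a polynomial of degree less than $r$, and $Z'$ is a subset of the unit disc of area at least $1/16$, then $|P(0)|\le A'\int_{Z'}|P|$, where $A'$ depends only on $r$. Indeed, normalize $P$ to have supremum norm $1$ on the disc. By compactness, the area of the part of the disc where $|P|\le\delta$ tends to $0$ with $\delta$, uniformly in $P$.

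Apply this, after rescaling, to the Taylor polynomial of $\kappa$ in normal coordinates at $(\sigma,\theta)$. The remainder on $Z$ is $\cO(\ell(\sigma)^r)$. Since $\kappa\ge0$, we obtain an absolute constant $A''$ such that
\[
\kappa(\sigma,\theta)\le\frac{A''}{\ell(\sigma)^2}\int_Z\kappa+C\ell(\sigma)^r
\le\frac{A''}{\ell(\sigma)}\int_{\sigma-\ell(\sigma)}^\sigma\bar\kappa(\tau)\,d\tau+C\ell(\sigma)^r .
\]
By \eqref{slow} and Fubini's theorem,
\[
\int_0^\varrho\ell(\sigma)\int_{\sigma-\ell(\sigma)}^\sigma\bar\kappa(\tau)\,d\tau\,d\sigma\le4\int_0^\varrho\bar\kappa\,\ell^2\,d\tau .
\]

Now put $\omega=\ell(\varrho)^{r/2}$ and $y(\sigma)=e^{-\omega(\varrho-\sigma)}\ell(\sigma)/\ell(\varrho)$. Then $y(0)=0$, $y(\varrho)=1$ and $\int_0^\varrho y^2\le1/(2\omega)$. Use $y$ as a test function in \eqref{index}, with time reversed. The last two displays give
\[
h(\varrho,\theta)\le\int_0^\varrho\bigl(y'^2+\kappa(\sigma,\theta)y^2\bigr)d\sigma
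\le\frac1{\ell(\varrho)^2}\int_0^\varrho\bigl(2\ell'^2+4A''\bar\kappa\ell^2\bigr)d\sigma+C\omega^2\int_0^\varrho y^2d\sigma .
\]
By \eqref{energy}, this proves \eqref{remez} with $A=\max\{2,4A''\}$.
\end{proof}

\begin{proposition}\label{prop:dist}
For each integer $N\ge1$ there are an absolute constant $b=b_N$ and constants $c,C,\eps_1>0$ with the following property. Let $\eps\le\eps_1$, $1\le s\le\eps^{-N}$, $v\in\cG_s$ and $R\ge2$. Put $q=\gamma_v(R)\in\tQ$, and let $x\in\tQ$ satisfy $d(x,\pi v)\le\eps$.
\begin{itemize}
\item[(a)] We have $\eps^{b}\le J(x,q)/J(\pi v,q)\le\eps^{-b}$.
\item[(b)] Let $s\le t\le R-1$, and let $w$ be the unit tangent vector of the segment from $x$ to $q$ at distance $R-t$ from $q$. Then $d(w,\Phi^tv)\le Ce^{-c\sqrt t}$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\theta_0$ and $\theta_1$ be the polar angles of $\pi v$ and $x$ about $q$, and let $I$ be the interval between them. In the annulus $|\varrho-R|\le\eps$, the function $J$ changes by at most a factor $2$ along each radius. Projecting the segment from $\pi v$ to $x$ radially shows that $\ell(R)\le2\eps$. We may assume $\theta_0\ne\theta_1$.

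Take $r=2N+2$ and put $\lambda(t)=\ell(R-t)$. Integrating \eqref{remez} gives, for $\theta\in I$ and $0\le t<R$,
\begin{equation}\label{int}
\int_{R-t}^Rh(\varrho,\theta)\,d\varrho\le A\log\frac{\lambda(0)}{\lambda(t)}+W(t),\qquad W(t)=C\int_0^t\lambda^{N+1}d\tau .
\end{equation}
For $\theta=\theta_0$ and $t\ge s$ the left side is at least $\sqrt t$, because $v\in\cG_s$ and $h_\varrho\ge h_\infty$. So, as long as $W(t)\le1$,
\begin{equation}\label{contr}
\lambda(t)\le2\eps\,e^{(1-\sqrt t)/A}\qquad\text{for } t\ge s .
\end{equation}
This in turn gives $W(t)\le C\eps^{N+1}(s+1)\le C\eps\le1/2$. By continuity, $W\le1/2$ on $[0,R)$, and \eqref{contr} holds for all $t\in[s,R)$. Circles of radius at least $1$ have bounded curvature, so (b) follows.

For (a), write
\[
\log\frac{J(R,\theta_1)}{J(R,\theta_0)}=\int_0^R\bigl(h(R-t,\theta_1)-h(R-t,\theta_0)\bigr)dt .
\]
Consider first the initial interval on which $\lambda(t)\ge\eps^{2N}$. By \eqref{int} and $h\ge0$, it contributes at most $2NA\log(1/\eps)+1$ in absolute value. By \eqref{holder} and \eqref{contr}, the remaining times contribute at most $Cs\eps^N+C\le C$. Thus (a) holds with $b=2NA+1$ when $\eps_1$ is small.
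\end{proof}

\section{A quantitative Hopf argument}\label{sec:hopf}

Throughout this section and the next, $T$ is a large parameter.

\begin{defn}
A continuous function $f\colon\cM\to[-1,1]$ is \emph{$T$-regular} with constant $C_0$ if $|f(v)-f(v')|\le C_0/T$ whenever $d(v,v')\le T^{-8}$.
\end{defn}

We show that a regular function which is again close to a regular function after a long time must be nearly constant.

\begin{proposition}\label{prop:hopf}
There is an absolute constant $\beta_0>0$ with the following property. Let $f$ and $g$ be $T$-regular with constant $C_0$, and let $f$ be $1$-Lipschitz along orbits. Suppose that for some $t\in[\sqrt T,T]$,
\[
\|f\circ\Phi^t-g\|_1\le C_0T^{-1/288}.
\]
Then $\|g-c_*\|_1\le CT^{-\beta_0}$ for some $c_*\in\mathbb{R}$. Here $C$ depends only on $C_0$ and the surface.
\end{proposition}

For the proof, put
\[
\eta=T^{-1/288},\qquad F=f\circ\Phi^{t/2},\qquad G=g\circ\Phi^{-t/2},
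\]
so that $\|F-G\|_1\le C\eta$. Define
\[
\osc(v)=\sup_{|\sigma|\le1/2}|F(\Phi^\sigma v)-F(v)| .
\]
Let $b=b_{324}$ be the constant of Proposition \ref{prop:dist}. To a large number $L$ we associate
\[
\rho=L^{-4},\qquad\eps=L^{-2},\qquad s=\eps^{-324},\qquad\Lambda=L^{24b+19}.
\]
By Lemma \ref{lem:good}, $\mu(\cM\setminus\cG_s)\le CL^{-18}$. Fix an absolute constant $\gamma_0>0$ so small that
\begin{equation}\label{param}
s\le T^{1/4}\quad\text{and}\quad\Lambda^2L^{18}\eta\le1\qquad\text{whenever }L\le T^{\gamma_0}.
\end{equation}

\subsection{The local estimate}

\begin{lemma}\label{lem:local}
Let $L\le T^{\gamma_0}$ be large, and let $u_L(v_0)<1$. There is a set $\cB\subset\cM$ that contains the ball of radius $c\rho$ about $v_0$, has measure at most $C\rho^3$, and satisfies
\begin{align}
\frac1{\mu(\cB)}\int_{\cB}\osc\,d\mu&\le CL^{-6},\label{loc1}\\
\frac1{\mu(\cB)^2}\int_{\cB}\int_{\cB}|F(v)-F(v')|\,d\mu(v)\,d\mu(v')&\le CL^{-6}+CL^{12}\|\osc\|_1 .\label{loc2}
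\end{align}
\end{lemma}

\begin{proof}
We work in $\tQ$. Let $x_0=\pi v_0$, and let $\zeta(y)$ be a unit speed geodesic with $\zeta(0)=x_0$, perpendicular to $v_0$. Denote by $(y,\theta)$ the unit vector at $\zeta(y)$ that makes the angle $\theta$ with the parallel translate of $v_0$, measured towards $\zeta'(y)$. Put
\[
\Sigma(\delta)=\{(y,\theta):|y|,|\theta|\le\delta\},\qquad\cB=\{\Phi^\sigma w:w\in\Sigma(\rho),\ |\sigma|\le\rho\}.
\]
In these coordinates $\mu$ is a constant multiple of $d\nu\,d\sigma$, where $d\nu=\cos\theta\,dy\,d\theta$.

Let $\Gamma$ be the circle of radius $T$ about $x_0$. The geodesic of a vector $v$ near $v_0$ meets $\Gamma$ at a point $p(v)$ in the past and at a point $q(v)$ in the future. Put $I^-=p(\Sigma(\rho))$ and $I^+=q(\Sigma(\rho))$.

\medskip\noindent\textbf{Step 1. Product structure.}
Let $p\in I^-$ and $q\in I^+$. At $\zeta(y)$, let $\theta^-(y)$ be the angle of the vector pointing away from $p$, and let $\theta^+(y)$ be the angle of the vector pointing to $q$. If $h^-$ and $h^+$ are the curvatures of the circles about $p$ and $q$, then
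\[
\frac{d\theta^-}{dy}=h^-\cos\theta^-,\qquad\frac{d\theta^+}{dy}=-h^+\cos\theta^+ .
\]
Hence $|\theta^\pm(y)|\le C(\rho+|y|)$. For $|y|\le L^{-5/2}$ both vectors lie in the ball of Lemma \ref{lem:cut}(d), so
\begin{equation}\label{angle}
1/(32L)\le h^-+h^+\le C .
\end{equation}
Thus $\theta^--\theta^+$ is $\cO(\rho)$ at $y=0$ and increases at a rate of at least $c/L$. It therefore vanishes at some $y=\cO(L^{-3})$. This means that the geodesic from $p$ to $q$ crosses $\Sigma(CL^{-3})$, at a vector that we call $w_{pq}$. In particular $I^-$ and $I^+$ are disjoint arcs, and $d(p,q)=2T+\cO(L^{-3})$.

We transfer $\nu$ to $I^-\times I^+$ by means of $w_{pq}$. Its total mass is $\cO(L^{-6})$. Parametrize $\Gamma$ by arc length. The classical formula for the measure of a set of geodesics reads
\begin{equation}\label{crofton}
d\nu=\bigl|\partial_p\partial_qd(p,q)\bigr|\,dp\,dq=\frac{\cos\alpha_p\cos\alpha_q}{J(p,q)}\,dp\,dq ,
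\end{equation}
where $\alpha_p$ and $\alpha_q$ are the angles between the geodesic and the normals to $\Gamma$. These angles are $\cO(1/T)$, by comparison with Euclidean triangles.

\medskip\noindent\textbf{Step 2. Good endpoints.}
Call a point of $\Gamma$ \emph{good} if some vector of $\cG_s$, based within $2\rho$ of $x_0$, points to it. Let $\cB'$ be the set of $v\in\cB$ for which $p(v)$ and $q(v)$ are both good. It contains every $v\in\cB$ such that $v$ and $-v$ lie in $\cG_s$. Hence
\begin{equation}\label{bad}
\mu(\cB\setminus\cB')\le CL^{-18}\le CL^{-6}\mu(\cB).
\end{equation}
Let $m$ be the law of $(p(v),q(v))$ when $v$ is distributed by $\mu(\cdot\,|\,\cB')$, and let $m^-$ and $m^+$ be its marginals. Then $m\le CL^8\nu$.

Put $j(q)=1/J(x_0,q)$, so that $\int_\Gamma j=2\pi$. If $q$ is good and $d(x,x_0)\le CL^{-3}$, then Proposition \ref{prop:dist}(a), applied to $x$ and to $x_0$, gives $L^{-4b}\le J(x,q)j(q)\le L^{4b}$. Combine this with \eqref{wronsk}, \eqref{angle} and \eqref{crofton}. For good $p\in I^-$ and good $q\in I^+$ we get
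\[
cL^{-8b}j(p)j(q)\le\frac{d\nu}{dp\,dq}\le CL^{8b+1}j(p)j(q).
\]
The measures $m^\pm$ are carried by good points, and by the upper bound their densities are at most $CL^{8b+9}j$. The lower bound now shows that, for large $L$,
\begin{equation}\label{dom}
m\le\Lambda\nu,\qquad m^-\times m^+\le\Lambda\nu .
\end{equation}

\medskip\noindent\textbf{Step 3. Functions of one endpoint.}
Let $|a-T|\le3$. Define $\hat F(q,a)$ to be the value of $F$ at the vector that points to $q$ and is based at distance $a$ from $q$, on the ray from $q$ through $x_0$. Define $\hat G(p,a)$ in the same way from $G$, using the vector that points away from $p$. Note that $\hat F(q,\cdot)$ is $1$-Lipschitz.

Let $p\in I^-$ and $q\in I^+$ be good. Let $w$ be the tangent vector of the geodesic from $p$ to $q$ at distance $a\in[T-2,T+2]$ from $q$. Apply Proposition \ref{prop:dist}(b) with $x=\pi w_{pq}$ and with $x=x_0$; this is allowed by \eqref{param}. After time $t/2$, the vector $w$ and the vector that defines $\hat F(q,a)$ are within $Ce^{-cT^{1/4}}\le T^{-8}$ of each other. The same holds for $p$ in backward time. Since $f$ and $g$ are $T$-regular,
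\begin{equation}\label{onept}
F(w)=\hat F(q,a)+\cO(1/T),\qquad G(w)=\hat G(p,d(p,q)-a)+\cO(1/T).
\end{equation}
Put
\[
E(p,q)=\int_{T-2}^{T+2}\bigl|\hat F(q,a)-\hat G(p,d(p,q)-a)\bigr|\,da .
\]
For good $p$ and $q$ we have $E(p,q)\le\int_{-3}^3|F-G|(\Phi^\sigma w_{pq})\,d\sigma+C/T$. The vectors $\Phi^\sigma w_{pq}$ fill a set of bounded diameter, which projects to $\cM$ with bounded multiplicity. So \eqref{dom} gives
\begin{equation}\label{EE}
\int E\,dm+\int E\,d(m^-\times m^+)\le C\Lambda\eta .
\end{equation}

\medskip\noindent\textbf{Step 4. The flow direction.}
Let $v$ and $v'$ be independent with law $\mu(\cdot\,|\,\cB')$, and let $(p,q)$ and $(p',q')$ be their endpoints. By \eqref{EE}, the sum
\[
E_4=E(p,q)+E(p,q')+E(p',q')+E(p',q)
\]
has expectation at most $C\Lambda\eta$. For $|a-T|\le1$ put
\[
a'=a+d(p,q')-d(p,q),\qquad\Delta=d(p,q)-d(p,q')+d(p',q')-d(p',q).
\]
The four terms of $E_4$ control the four successive differences in the list
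\begin{equation}\label{chain}
\hat F(q,a),\quad\hat G(p,d(p,q)-a),\quad\hat F(q',a'),\quad\hat G(p',d(p',q')-a'),\quad\hat F(q,a-\Delta).
\end{equation}
Therefore $\int_{T-1}^{T+1}|\hat F(q,a)-\hat F(q,a-\Delta)|\,da\le E_4$.

If $\Delta\neq0$, the running mean $\Delta^{-1}\int_{a-\Delta}^a\hat F(q,\cdot)$ thus has total variation at most $E_4/|\Delta|$ on $[T-1,T+1]$. It differs from $\hat F(q,a)$ by at most $|\Delta|$. By \eqref{onept},
\begin{equation}\label{oscv}
\osc(v)\le2|\Delta|+E_4/|\Delta|+C/T .
\end{equation}

The mixed derivative in \eqref{crofton} does not vanish, so it has constant sign on $I^-\times I^+$. Hence $|\Delta|=\nu([p,p']\times[q,q'])$, and \eqref{dom} gives
\[
\Lambda^{-1}m^-([p,p'])\,m^+([q,q'])\le|\Delta|\le CL^{-6}.
\]
The points $p$ and $p'$ are independent with the nonatomic law $m^-$. So $m^-([p,p'])\ge L^{-6}$ with probability at least $1-2L^{-6}$, and the same holds for $q$ and $q'$. Thus $|\Delta|\ge\Lambda^{-1}L^{-12}$ with probability at least $1-4L^{-6}$. On the complementary event we use $\osc\le2$.

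Taking expectations in \eqref{oscv}, we find that the mean of $\osc$ over $\cB'$ is at most $CL^{-6}+C\Lambda^2L^{12}\eta$. By \eqref{param} and \eqref{bad}, this proves \eqref{loc1}.

\medskip\noindent\textbf{Step 5. The transverse directions.}
Use the first two differences in \eqref{chain}, and integrate over $|a-T|\le1/4$. With \eqref{onept} we obtain
\[
|F(v)-F(v')|\le\osc(v)+\osc(v')+2E(p,q)+2E(p,q')+C/T .
\]
The mean of $\osc$ over $\cB'$ is at most $C\rho^{-3}\|\osc\|_1$. Now \eqref{loc2} follows from \eqref{EE}, \eqref{param} and \eqref{bad}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:hopf}}

For any $L$, the set $\Omega_L=\{u_L<1\}$ can be covered by $\cO(\rho^{-3})$ balls of radius $c\rho/2$ with centers in $\Omega_L$. Here $c$ is the constant of Lemma \ref{lem:local}.

First take $L=T^{\gamma_0}$. Summing \eqref{loc1} over such a cover and using \eqref{muL}, we get
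\[
\|\osc\|_1\le CL^{-6}+2\mu(u_L=1)\le CT^{-\gamma_0/18}.
\]

From now on take $L=T^{\gamma_0/324}$, so that $\|\osc\|_1\le CL^{-18}$. By \eqref{loc2}, the mean oscillation of $F$ on the ball of radius $c\rho$ about \emph{every} point of $\Omega_L$ is $\cO(L^{-6})$. Let $F^\flat$ be the average of $F$ against a smooth probability kernel supported at distance at most $c\rho/2$. We choose the kernel of size $\cO(\rho^{-3})$, with gradient $\cO(\rho^{-4})$. Then $|F^\flat|\le1$, and
\begin{equation}\label{flat}
\sup_{\Omega_L}|\nabla F^\flat|\le C\rho^{-1}L^{-6}=CL^{-2},\qquad\int_{\Omega_L}|F-F^\flat|\,d\mu\le CL^{-6}.
\end{equation}

The set $\Omega_L$ may be disconnected, so we use the averaging inequality once more. Since $\cM_0$ is a fixed solid torus contained in $\Omega_L$, there is $c_*\in[-1,1]$ with $|F^\flat-c_*|\le CL^{-2}$ on $\cM_0$. Consider the Lipschitz function
\[
u=|F^\flat-c_*|\,(1-u_L).
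\]
By \eqref{flat} and Lemma \ref{lem:cut}, $\|Xu\|_2\le C/L$ and $\|Hu\|_2\le CL^{8/9}$. Thus \eqref{avg2} gives $\mu(u)\le CL^{-1/18}$. Finally, by \eqref{flat}, \eqref{muL} and \eqref{param},
\[
\|g-c_*\|_1\le\|F-c_*\|_1+C\eta\le\mu(u)+2\mu(u_L)+CL^{-6}\le CL^{-1/18}.
\]
This proves the proposition with $\beta_0=\gamma_0/(324\cdot18)$. \qed

\section{Proof of Theorem \ref{thm:mix}}\label{sec:mix}

Let $\varphi,\psi\in C^1(\cM)$ and their gradients be bounded by $1$, and let $\mu(\varphi)=0$. We estimate $C_T(\varphi,\psi)$ for large $T$. We shall average $\varphi\circ\Phi^\tau$ over tiny unstable arcs and show that the norm of this average almost decreases with $\tau$. At some time the norm must stall, and then Proposition \ref{prop:hopf} applies.

\subsection{Averages along unstable arcs}

Define the vector fields
\[
U(v)=H+h_T(-v)V,\qquad S(v)=H-h_T(v)V .
\]
They are bounded, and their derivatives are $\cO(T^2)$ by Lemma \ref{lem:h}(b). The integral curve $a\mapsto e^{aU}v$ consists of the outer normals to the circle of radius $T$ about $\gamma_v(-T)$, and its base point moves with unit speed. Put $\delta=T^{-4}$ and
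\[
\cA f(v)=\frac1{2\delta}\int_{-\delta}^{\delta}f(e^{aU}v)\,da .
\]

\begin{lemma}\label{lem:A}
The operator $\cA$ has the following properties.
\begin{itemize}
\item[(a)] If $|f|,|g|\le1$, then $\langle\cA f,g\rangle=\langle f,\cA g\rangle+\cO(1/T)$ and $\|\cA f\|_2^2\le\|f\|_2^2+C/T$.
\item[(b)] For $0\le\tau\le T$, the functions $\cA(\varphi\circ\Phi^\tau)$ and $\cA^2(\varphi\circ\Phi^\tau)$ are $T$-regular, with a constant that depends only on the surface.
\item[(c)] If $g$ is $T$-regular with that constant and $\sqrt T\le t\le T/2$, then
\[
\|\cA(g\circ\Phi^{-t})-g\circ\Phi^{-t}\|_1\le CT^{-1/72}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) The divergence of $U$ is $\cO(T^2)$, so the Jacobian of $e^{aU}$ is $1+\cO(T^{-2})$ for $|a|\le\delta$. Change variables and use Jensen's inequality.

(b) Let $F=\varphi\circ\Phi^\tau$. By \eqref{jacobi}, $D\Phi^\tau S=z(\tau)H+z'(\tau)V$, where $z$ is convex and decreases from $1$ to $0$ on $[0,T]$. Hence $|SF|\le C$. Also $|XF|\le1$. So, up to $\cO(\delta)$, the value $\cA F(v')$ is the mean of $F\circ\Psi_{v'}$ over the cube $[-\delta,\delta]^3$, where
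\[
\Psi_{v'}(a_1,a_2,a_3)=\Phi^{a_3}e^{a_2S}e^{a_1U}v'.
\]

Use normal coordinates centered at $v$, and let $d(v,v')\le T^{-8}=\delta^2$. Let $P$ be the matrix with columns $U(v)$, $S(v)$, $X(v)$. Since $h_T\ge1/T$, we have $\|P^{-1}\|\le CT$. On the cube, $D\Psi_{v'}=P+\cO(T^2\delta)$. Therefore $P^{-1}\Psi_{v'}$ has derivative $\mathrm{Id}+\cO(1/T)$, and it moves the origin by $\cO(T\delta^2)$. It is thus injective, with Jacobian $1+\cO(1/T)$. Its image lies between the two centered cubes of half-side $(1\pm C/T)\delta$.

It follows that, up to $\cO(1/T)$, the value $\cA F(v')$ is the mean of $F$ over $P[-\delta,\delta]^3$. This mean does not depend on $v'$, so $\cA F$ is $T$-regular. The maps $e^{aU}$ with $|a|\le\delta$ are $2$-Lipschitz, so $\cA^2F$ is $T$-regular too.

(c) Suppose that $-v\in\cG_t$. Apply Proposition \ref{prop:dist}(b) to $-v$, with $N=1$, $\eps=\delta$, $s=t$ and $R=T$. For $|a|\le\delta$ it gives
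\[
d(\Phi^{-t}e^{aU}v,\Phi^{-t}v)\le Ce^{-c\sqrt t}\le T^{-8}.
\]
So the difference in (c) is $\cO(1/T)$ at $v$. By Lemma \ref{lem:good}, the remaining vectors have measure at most $Ct^{-1/36}\le CT^{-1/72}$.
\end{proof}

\subsection{Decay of correlations}

Let $n=\lceil T^{1/144}\rceil$ and $t=T/n$. For $0\le k\le n$ put
\[
F_k=\varphi\circ\Phi^{kt},\qquad f_k=\cA F_k,\qquad g_k=\cA^2F_k,\qquad N_k=\|f_k\|_2^2\in[0,1].
\]
By Lemma \ref{lem:A}, for $k<n$,
\begin{align*}
N_{k+1}&=\langle F_{k+1},g_{k+1}\rangle+\cO(1/T)=\langle F_k,g_{k+1}\circ\Phi^{-t}\rangle+\cO(1/T)\\
&=\langle f_k,g_{k+1}\circ\Phi^{-t}\rangle+\cO(T^{-1/72}).
\end{align*}
Moreover $\|g_{k+1}\|_2^2\le N_{k+1}+C/T$. Expanding the square, we obtain
\begin{equation}\label{mono}
0\le\|f_k\circ\Phi^t-g_{k+1}\|_2^2\le N_k-N_{k+1}+CT^{-1/72}.
\end{equation}
Choose $k<n$ with $N_k-N_{k+1}\le1/n$. For this $k$,
\[
\|f_k\circ\Phi^t-g_{k+1}\|_1\le CT^{-1/288}.
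\]

Put $\sigma=T^{-\beta_0/2}$ and $\cI f=\frac12\int_0^\sigma f\circ\Phi^\tau d\tau$. The operator $\cI$ commutes with the flow and does not increase the $L^1$ norm. It preserves $T$-regularity, up to a fixed factor in the constant. Also $|X\cI f_k|=\frac12|f_k\circ\Phi^\sigma-f_k|\le1$. So Proposition \ref{prop:hopf} applies to $\cI f_k$ and $\cI g_{k+1}$, and gives
\[
\|\cI g_{k+1}-c_*\|_1\le CT^{-\beta_0}.
\]
Since $|XF_{k+1}|\le1$ and $\mu(F_{k+1})=0$,
\[
\langle F_{k+1},g_{k+1}\rangle=\frac2\sigma\langle F_{k+1},\cI g_{k+1}-c_*\rangle+\cO(\sigma)=\cO(T^{-\beta_0/2}).
\]
Thus $N_{k+1}\le CT^{-\beta_0/2}$. By \eqref{mono}, $N_n\le N_{k+1}+CnT^{-1/72}$. As $\beta_0<1/72$, this gives $N_n\le CT^{-\beta_0/2}$.

Finally $|\cA\psi-\psi|\le C\delta$, so by Lemma \ref{lem:A}(a),
\begin{equation}\label{C1}
|C_T(\varphi,\psi)|=|\langle F_n,\psi\rangle|\le|\langle f_n,\psi\rangle|+C/T\le CT^{-\beta_0/4}.
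\end{equation}

Now let $f$ and $g$ have $C^\alpha$ norm at most $1$. Mollifying at scale $\eps$ changes them by $\cO(\eps^\alpha)$ and produces functions of $C^1$ norm $\cO(1/\eps)$. After subtracting means and rescaling, \eqref{C1} gives
\[
|C_T(f,g)|\le C\eps^\alpha+C\eps^{-2}T^{-\beta_0/4}.
\]
Take $\beta=\beta_0/12$ and $\eps=T^{-\beta}$. This proves Theorem \ref{thm:mix} for large times. Bounded times are covered by increasing $C$. \qed

\section{Applications}\label{sec:app}

\subsection{Hitting times and ergodic averages}

In the inducing scheme one assumes a polynomial tail for the time needed to reach a reference set. For nonpositively curved surfaces such a tail holds for every open set.

\begin{corollary}
Assume {\rm(\textbf{H1})--(\textbf{H2})}.
\begin{itemize}
\item[(a)] For every nonempty open set $\mathcal U\subset\cM$ there is $C_{\mathcal U}>0$ such that for all $t\ge1$,
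\[
\mu\{v:\Phi^\tau v\notin\mathcal U\ \text{for all }\tau\in[0,t]\}\le C_{\mathcal U}\,t^{-\beta}.
\]
\item[(b)] If $f$ is Lipschitz, then for almost every $v$,
\[
\frac1t\int_0^tf(\Phi^\tau v)\,d\tau=\mu(f)+\cO(t^{-\beta/4}).
\]
\end{itemize}
\end{corollary}

\begin{proof}
By Theorem \ref{thm:mix}, the average of a Lipschitz function over $[0,t]$ has variance $\cO(t^{-\beta})$. For (a), apply Chebyshev's inequality to a bump function supported in $\mathcal U$.

For (b), let $t_j=j^{4/\beta}$. The average over $[0,t_j]$ differs from $\mu(f)$ by more than $1/j$ only on a set of measure $\cO(j^{-2})$. Between $t_j$ and $t_{j+1}$ the average changes by $\cO(1/j)$. The Borel--Cantelli lemma finishes the proof.
\end{proof}

\subsection{Surfaces with a prescribed flat set}

The zero set of the curvature in our theorems can be any proper closed subset $Z\subset Q$. To see this, start from a smooth metric $g_0$ with curvature $K_0$. Choose a smooth function $k\ge0$ that vanishes exactly on $Z$. By the Gauss--Bonnet formula we can scale it so that $K_0+k$ has integral zero. Solve $\Delta_{g_0}w=K_0+k$. The metric $e^{2w}g_0$ has curvature $-e^{-2w}k$, so it satisfies (\textbf{H1})--(\textbf{H2}).

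For example, $Z$ may be a Sierpi\'nski carpet of positive area. The region of negative curvature then has infinitely many components, and the curvature vanishes to infinite order at almost every point of $Z$. The hypotheses of \cite{Wu,WLW,LMM1,LMM2} fail for such a surface. By Theorems \ref{thm:erg} and \ref{thm:mix}, its geodesic flow is Bernoulli and polynomially mixing.

\begin{thebibliography}{GLPS}
\small

\bibitem[Ba]{Ba} M. Babillot, On the mixing property for hyperbolic systems, \emph{Israel J. Math.} \textbf{129} (2002).

\bibitem[BBM]{BBM} P. B\'alint, O. Butterley and I. Melbourne, Polynomial decay of correlations for flows, including Lorentz gas examples, \emph{Comm. Math. Phys.} \textbf{368} (2019).

\bibitem[BB]{BB} W. Ballmann and M. Brin, On the ergodicity of geodesic flows, \emph{Ergodic Theory Dynam. Systems} \textbf{2} (1982).

\bibitem[BP]{BP} L. Barreira and Ya. Pesin, \emph{Nonuniform Hyperbolicity}, Cambridge University Press, 2007.

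\bibitem[BMT]{BMT} H. Bruin, I. Melbourne and D. Terhesiu, Sharp polynomial bounds on decay of correlations for multidimensional nonuniformly hyperbolic systems and billiards, \emph{Ann. H. Lebesgue} \textbf{4} (2021).

\bibitem[Bu]{Bu} K. Burns, Hyperbolic behaviour of geodesic flows on manifolds with no focal points, \emph{Ergodic Theory Dynam. Systems} \textbf{3} (1983).

\bibitem[BM]{BM} K. Burns and V. Matveev, Open problems and questions about geodesics, \emph{Ergodic Theory Dynam. Systems} \textbf{41} (2021).

\bibitem[Ch]{Ch} N. Chernov, Markov approximations and decay of correlations for Anosov flows, \emph{Ann. of Math.} \textbf{147} (1998).

\bibitem[CZ]{CZ} N. Chernov and H.-K. Zhang, Billiards with polynomial mixing rates, \emph{Nonlinearity} \textbf{18} (2005).

\bibitem[Do]{Do} D. Dolgopyat, On decay of correlations in Anosov flows, \emph{Ann. of Math.} \textbf{147} (1998).

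\bibitem[GN]{GN} M. Gerber and V. Ni\c{t}ic\u{a}, H\"older exponents of horocycle foliations on surfaces, \emph{Ergodic Theory Dynam. Systems} \textbf{19} (1999).

\bibitem[GW]{GW} M. Gerber and A. Wilkinson, H\"older regularity of horocycle foliations, \emph{J. Differential Geom.} \textbf{52} (1999).

\bibitem[GLPS]{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, Regularity of the moments of the solution of a transport equation, \emph{J. Funct. Anal.} \textbf{76} (1988).

\bibitem[Go]{Go} S. Gou\"ezel, Sharp polynomial estimates for the decay of correlations, \emph{Israel J. Math.} \textbf{139} (2004).

\bibitem[GK]{GK} V. Guillemin and D. Kazhdan, Some inverse spectral results for negatively curved 2-manifolds, \emph{Topology} \textbf{19} (1980).

\bibitem[Ho]{Ho} E. Hopf, Statistik der geod\"atischen Linien in Mannigfaltigkeiten negativer Kr\"ummung, \emph{Ber. Verh. S\"achs. Akad. Wiss. Leipzig} \textbf{91} (1939).

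\bibitem[LMM1]{LMM1} Y. Lima, C. Matheus and I. Melbourne, Polynomial decay of correlations for nonpositively curved surfaces, \emph{Trans. Amer. Math. Soc.} \textbf{377} (2024).

\bibitem[LMM2]{LMM2} Y. Lima, C. Matheus and I. Melbourne, Superdiffusive central limit theorems for geodesic flows on nonpositively curved surfaces, preprint.

\bibitem[Ot]{Ot} J.-P. Otal, Sur la g\'eom\'etrie symplectique de l'espace des g\'eod\'esiques d'une vari\'et\'e \`a courbure n\'egative, \emph{Rev. Mat. Iberoamericana} \textbf{8} (1992).

\bibitem[PSU]{PSU} G. Paternain, M. Salo and G. Uhlmann, Invariant distributions, Beurling transforms and tensor tomography in higher dimensions, \emph{Math. Ann.} \textbf{363} (2015).

\bibitem[Pe]{Pe} Ya. Pesin, Geodesic flows on closed Riemannian manifolds without focal points, \emph{Math. USSR-Izv.} \textbf{11} (1977).

\bibitem[Sa]{Sa} O. Sarig, Subexponential decay of correlations, \emph{Invent. Math.} \textbf{150} (2002).

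\bibitem[VZ]{VZ} S. Vaienti and H.-K. Zhang, Optimal bounds for decay of correlations and $\alpha$-mixing for nonuniformly hyperbolic dynamical systems, arXiv:1605.01793.

\bibitem[Wu]{Wu} W. Wu, On the ergodicity of geodesic flows on surfaces of nonpositive curvature, \emph{Ann. Fac. Sci. Toulouse Math.} \textbf{24} (2015).

\bibitem[WLW]{WLW} W. Wu, F. Liu and F. Wang, On the ergodicity of geodesic flows on surfaces without focal points, \emph{Ergodic Theory Dynam. Systems} \textbf{43} (2023).

\bibitem[Y]{Y99} L.-S. Young, Recurrence times and rates of mixing, \emph{Israel J. Math.} \textbf{110} (1999).

\end{thebibliography}

\end{document}
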